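\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Hd}{\mathcal{H}_d}
\newcommand{\Tb}{T_{\rm bif}}
\newcommand{\mb}{\mu_{\rm bif}}
\newcommand{\Crit}{{\rm Crit}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\ii}{\mathrm{i}}

\title{{\bf The support of the bifurcation measure has almost full volume in higher dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $k\geq 2$. We prove that, outside a set of volume $e^{-cd^{k-1}}$, an endomorphism of $\Pp^k(\Cc)$ of large degree $d$ lies in the interior of the support of the bifurcation measure and has no non-trivial stable deformation. We also show that, in every degree, the bifurcation locus is neither the closure of its interior nor the support of the bifurcation measure.
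\end{abstract}

Classification: 37F46, 37F80, 32U40, 60G15.

\section*{{\bf Introduction}}

Let $(f_\lambda)_{\lambda\in Y}$ be a holomorphic family of endomorphisms of $\Pp^k$ of degree $d\geq2$. Denote by $\mu_\lambda$ the equilibrium measure of $f_\lambda$ and by $L(\lambda)$ the sum of its Lyapunov exponents. The function $L$ is continuous and psh, and $\Tb=dd^cL$ is the bifurcation current of DeMarco (\cite{DeM}) and Bassanelli--Berteloot (\cite{BB}). The family is called {\it stable} if $\Tb=0$. Berteloot, Bianchi and Dupont showed in \cite{BBD} that this is equivalent to several dynamical notions of stability.

Let $\Hd$ be the space of all endomorphisms of $\Pp^k$ of degree $d$. The support of $\Tb$ in $\Hd$ is the {\it bifurcation locus} ${\rm Bif}$. Put $D_d=\dim\Hd-\dim{\rm PGL}_{k+1}$. The current $\mb=\Tb^{D_d}$ is the lift to $\Hd$ of the {\it bifurcation measure} of the moduli space, and we call it by the same name.

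For $k=1$, the bifurcation locus is nowhere dense (\cite{MSS}, \cite{Ly}), although the support of $\mb$ has positive volume (\cite{AGMV}). Here the critical set consists of finitely many marked points, and bifurcation measures of marked points behave much like equilibrium measures: they have maximal entropy (\cite{DGV}), and De Th\'elin proved that they are exponentially mixing (\cite{DeT}).

For $k\geq2$, the critical set is a hypersurface, and the first problem is to locate the measure. After examples of Bianchi and Taflin in special families (\cite{BT}), Dujardin proved that ${\rm Bif}$ has interior points in $\Hd$ (\cite{Du1}). More of them were found near product maps by Taflin (\cite{Ta}) and near Latt\`es maps by Biebler (\cite{Bi}). Gauthier, Taflin and Vigny then showed that the support of $\mb$ has interior points (\cite{GTV}, see also \cite{GT}). All these open sets are constructed near special maps, and the constructions do not say whether such robust bifurcations are rare or typical.

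We show that they are typical. The space $\Hd$ is a Zariski open subset of the projectivization of $H^0(\Pp^k,\mathcal O(d))^{k+1}$. The unitarily invariant $L^2$ product on this vector space defines a Fubini--Study volume on $\Hd$, which we normalize to be a probability measure ${\rm vol}$. Say that $f$ is {\it rigid} if, in every stable family with $f_{\lambda_0}=f$, the maps $f_\lambda$ are conjugate to $f$ in ${\rm PGL}_{k+1}$ for $\lambda$ close to $\lambda_0$.

\begin{Thm}\label{Th1}
Let $k\geq2$. There exist $c>0$ and $d_0$ such that, for every $d\geq d_0$, there is an open set $\mathcal R_d\subset\Hd$ with the following properties:
\begin{enumerate}
\item ${\rm vol}(\mathcal R_d)\geq1-e^{-cd^{k-1}}$,
\item $\mathcal R_d$ is contained in the support of $\mb$,
\item almost every map in $\mathcal R_d$ is rigid.
\end{enumerate}
\end{Thm}

\begin{Cor}
For $k\geq2$ and $d\geq d_0$, the closure of the stability locus $\Hd\setminus{\rm Bif}$ has volume at most $e^{-cd^{k-1}}$.
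\end{Cor}

For $k=1$ this closure is the whole space. We do not claim that the exponent $k-1$ is optimal.

Theorem \ref{Th1} comes from a deterministic criterion. We call a map {\it rich} if, at the scale $d^{-1/2}$, it looks like a fold somewhere and like certain projective maps at sufficiently many places (see Definition \ref{rich}). This is an open condition.

\begin{Thm}\label{Th2}
Let $k\geq2$ and let $d$ be large. Every rich map belongs to the support of $\mb$, and almost every rich map is rigid.
\end{Thm}

Two questions on the global structure of ${\rm Bif}$ have been raised for $k\geq2$ (see Dujardin \cite{Du1}, \cite{Du2} and Astorg--Bianchi \cite{AB}). Is it the closure of its interior? Is it equal to the support of $\mb$? Astorg and Bianchi proved the equality of the supports in families of polynomial skew products whose base is not exceptional and has a Julia set which is not totally disconnected. By Theorem \ref{Th1}, both properties hold outside a set of very small volume. Nevertheless, both are false.

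\begin{Thm}\label{Th3}
Let $k\geq2$, $d\geq2$ and $1\leq p\leq d/2$. There is an open set $\Omega\subset\Hd$ in which $\Tb^p\neq0$, $\Tb^{p+1}=0$, and the stable maps are dense. In particular, ${\rm Bif}$ is neither the closure of its interior nor the support of $\mb$.
\end{Thm}

A rich map has a repeller which meets an open family of hypersurfaces. This is a blender in the sense of Bonatti and D\'iaz (\cite{BD}), a tool brought to this subject in \cite{Du1} and \cite{Ta}. Its construction from a large number of preimages is close in spirit to \cite{Bi}, and randomness was already used to produce robust intersections in \cite{MY}. We find the required preimages by the barrier method of Nazarov--Sodin and Gayet--Welschinger (\cite{NS}, \cite{GW}). As in \cite{GTV}, we reach the top power of $\Tb$ by excluding stable subfamilies. The argument of \cite{GTV} uses a saddle point and the multiplier spectrum. Ours constructs a projective conjugacy directly, by zooming in on a quasiconformal map at a point of differentiability, as in Tukia's work on M\"obius groups (\cite{Tu}). The examples of Theorem \ref{Th3} are complex analogues of partially hyperbolic sets without strong connections (\cite{BC}).

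The first section recalls some bifurcation theory and proves Theorem \ref{Th2}. In the second, we show that a random map is rich, which gives Theorem \ref{Th1}. The third contains the proof of Theorem \ref{Th3}.

\section{\bf Proof of Theorem \ref{Th2}}

\subsection{\bf Background in bifurcation theory}\label{background}

Consider a holomorphic family over a complex manifold $Y$. Put $\widehat f(\lambda,z)=(\lambda,f_\lambda(z))$, and let $\pi:Y\times\Pp^k\to Y$ be the projection. Let $\omega$ be the Fubini--Study form, with $\int\omega^k=1$. A hat denotes the pull-back to $Y\times\Pp^k$ of a form on $\Pp^k$. We have
$$\widehat\omega_n:=d^{-n}(\widehat f^n)^*\widehat\omega=\widehat T+dd^cv_n,$$
where $v_n$ is continuous and locally uniformly $O(d^{-n})$, and $\widehat T$ is a positive closed current with continuous potentials such that $\widehat f^*\widehat T=d\,\widehat T$. The slices of $\widehat T^k$ are the measures $\mu_\lambda$, whose supports are totally invariant (see \cite{DS}). Write $T_Y=dd^cL$ for the bifurcation current of the family. If $[\Crit]$ is the critical divisor of $\widehat f$, the formula of Bassanelli and Berteloot (\cite{BB}) is
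\begin{equation}\label{eqBB}
T_Y=\pi_*(\widehat T^k\wedge[\Crit]).
\end{equation}

The next lemma is a version of the usual criterion at Misiurewicz parameters (compare \cite{BBD}, \cite{AB}, \cite{GTV}).

\begin{Lem}\label{slice}
Assume that $Y$ is connected, and let $W\subset\Pp^k$ be a domain with $\mu_\lambda(W)>0$ for every $\lambda$. Let $\theta\not\equiv0$ be a holomorphic function on $Y$. Suppose that $\theta\circ\pi$ is a locally uniform limit on $Y\times W$ of holomorphic functions $\Theta_n$ such that $\{\Theta_n=0\}\subset\widehat f^{n+1}(\Crit)$.

Let $Z$ be a non-empty open subset of the regular part of $\{\theta=0\}$. If $T_Z^m\neq0$, which is automatic for $m=0$, then $T_Y^{m+1}\neq0$.
\end{Lem}

\begin{proof}
We may assume that $Y$ is a ball with K\"ahler form $\beta$. Put $R=T_Y^m\wedge\beta^{\dim Z-m}$ and suppose that $T_Y^{m+1}=0$. By (\ref{eqBB}), the positive measure $\pi^*R\wedge\widehat T^k\wedge[\Crit]$ is zero. Pushing it forward gives $\pi^*R\wedge\widehat T^k\wedge\widehat f^{n+1}_*[\Crit]=0$. Hence $\pi^*R\wedge\widehat T^k\wedge[\Theta_n=0]=0$ on $Y\times W$.

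The divisors of the $\Theta_n$ converge to that of $\theta\circ\pi$, and all the potentials are continuous. So the measure $\pi^*R\wedge\widehat T^k$ vanishes on $Z\times W$. Its mass there is $\int_Z\mu_\lambda(W)\,T_Z^m\wedge\beta^{\dim Z-m}$, and therefore $T_Z^m=0$.
\end{proof}

\subsection{\bf Rich maps}\label{secrich}

Write $z=(z_1,\dots,z_k)=(x,y)\in\Cc\times\Cc^{k-1}$, and let $B$ be the open unit ball of $\Cc^k\subset\Pp^k$. Put
$$s=d^{-1/2},\qquad \kappa=1/100.$$
We choose three constants $\eta,\rho,\delta$, in this order and depending only on $k$. We then take $d$ large, so that in particular $s\leq\eta^2$ and $\rho s<1/8$. The constant $\eta>0$ is small. Throughout this section, the constants in $O(\cdot)$ depend only on $k$, and not on $\eta$, $\rho$ or $\delta$.

Let $M(x,y)=(\ii x,y/2)$. Let $\mathcal A$ be the set of the following $2k$ automorphisms of $\Pp^k$:
$$A_1={\rm id},\qquad A_l(x,y)=(x+\eta y_{l-1},y)\quad(2\leq l\leq k),\qquad A_l'(z)=\frac z{1+\eta z_l}\quad(1\leq l\leq k).$$
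Our {\it models} are the maps from $\Cc^k$ to $\Pp^k$ given by
$$P_A=(MA)^{-1}\quad(A\in\mathcal A),\qquad P_{\rm fold}(x,y)=(x^2,y).$$

Each $P_A(\Cc^k)$ is the complement of a hyperplane and contains $3\overline B$. These sets cover $\Pp^k$, and their pairwise intersections are connected. Choose open sets $V_A\Subset P_A(\Cc^k)$ which still cover $\Pp^k$. Then take $\rho\geq10$ so large that the sets $U_A=P_A((\rho-2)B)$ satisfy:
\begin{equation}\label{eqcover}
\begin{array}{l}
V_A\cup3\overline B\subset U_A,\mbox{ and }V_A\cap V_{A'}\mbox{ lies in the component}\\
\mbox{of }U_A\cap U_{A'}\mbox{ which contains }B.
\end{array}
\end{equation}

We say that $f\in\Hd$ {\it displays} the model $P$ at a point $o\in\frac12\overline B$ if
$$\dist\big(f(o+s\zeta),P(\zeta)\big)<\delta\qquad\mbox{for all }\|\zeta\|\leq\rho,$$
where $\dist$ is the Fubini--Study distance. By the Cauchy estimates and the inverse function theorem, we can choose $\delta$ so small that the following two facts hold.

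If $f$ displays $P_A$ at $o$, then $f$ has an inverse branch $g:U_A\to B(o,\rho s)$ with
\begin{equation}\label{eqbranch}
\|s^{-1}(g-o)-MA\|_{C^2(2B)}\leq\eta^2.
\end{equation}
If $f$ displays $P_{\rm fold}$ at $o$, then a piece of its critical set near $o$ is mapped onto a graph $\{x=\varphi(y),\ \|y\|<2\}$ with $\|\varphi\|_{C^1}\leq\kappa$. Both $g$ and $\varphi$ depend holomorphically on $f$.

Let $\mathcal S$ be the set of holomorphic functions $\Psi=x+\psi$ on $B$ with $\|D\psi\|\leq\kappa$ and $|\psi(0)|\leq1/4$.

\begin{Def}\label{rich}
A map $f\in\Hd$ is {\it rich} if it displays $P_{\rm fold}$ at some point, and if there is a finite list of pairs $(o_j,A^{(j)})\in\frac12\overline B\times\mathcal A$ such that $f$ displays $P_{A^{(j)}}$ at $o_j$ and:
\begin{enumerate}
\item every element of $\mathcal A$ occurs in the list,
\item every point of $\frac12B$ is at distance at most $\eta$ from some $o_j$,
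\item for every $\Psi\in\mathcal S$, there is $j$ with $|\Psi(o_j)|\leq s/10$.
\end{enumerate}
We denote by $\mathcal R_d$ the set of rich maps.
\end{Def}

The same points and the same list work for all nearby maps, so $\mathcal R_d$ is open. Theorem \ref{Th2} is local, and we fix a connected open set $U\subset\mathcal R_d$ on which these data are constant. For $f\in U$, we obtain inverse branches $g_j$, which may be repeated, and a function
$$\Phi=x-\varphi(y)\in\mathcal S$$
whose zeros are critical values of $f$. When $f$ varies, we indicate the parameter by a subscript.

Since the $U_A$ cover $\Pp^k$, we have $f(B)=\Pp^k$. So $B$ meets the support of $\mu_f$, and $\mu_f(B)>0$.

\subsection{\bf The repeller}

By (\ref{eqbranch}), we have $Dg_j=s(M+O(\eta))$ on $2B$. In particular $\|Dg_j\|\leq2s$ and $g_j(B)\subset B(o_j,2s)$. For a word $w=j_1\cdots j_n$, put $g_w=g_{j_1}\circ\cdots\circ g_{j_n}$. An infinite word $\gamma$ is called an {\it itinerary}, and $\gamma|n$ is its prefix of length $n$. The point $\gamma(f)=\lim g_{\gamma|n}(0)$ depends holomorphically on $f$. These points form a compact set $X_f\subset\frac23B$.

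Let $\mathcal P$ be the set of functions $\Psi=a(x+\psi)$ on $B$ with $a\in\Cc^*$ and $\|D\psi\|\leq\kappa$. Define the {\it size} of such a function by $[\Psi]=|\partial_x\Psi(0)|$. Note that $\|D\Psi\|\leq2[\Psi]$.

\begin{Lem}\label{blender}
Let $f\in U$ and $\Psi\in\mathcal P$.
\begin{enumerate}
\item For every $j$, we have $\Psi\circ g_j\in\mathcal P$ and $\frac s2[\Psi]\leq[\Psi\circ g_j]\leq2s[\Psi]$.
\item The set $\Psi(X_f)$ contains the closed disc with center $\Psi(0)$ and radius $[\Psi]/5$. Moreover, every function in $\mathcal S$ has a zero on $X_f$.
\end{enumerate}
\end{Lem}

\begin{proof}
By the Cauchy estimates, $D\psi=D\psi(o_j)+O(s)$ on $g_j(B)$. Hence
$$D(\Psi\circ g_j)=as\Big(\ii\,(1+\partial_x\psi(o_j))\,dx+\tfrac12\partial_y\psi(o_j)\,dy+O(\eta)\Big).$$
So $\Psi\circ g_j=a'(x+\psi')$, where $a'=\ii as(1+\partial_x\psi(o_j))$ and $\|D\psi'\|\leq\frac{\kappa/2+O(\eta)}{1-\kappa}\leq\kappa$. This proves the first point.

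Now let $\Psi\in\mathcal S$, and choose $j$ with $|\Psi(o_j)|\leq s/10$. Since $g_j(0)=o_j+O(\eta^2s)$, we get $|\psi'(0)|=|\Psi(g_j(0))|/|a'|\leq1/4$. Thus $\Psi\circ g_j/a'$ is again in $\mathcal S$. Repeating this, we obtain an itinerary $\gamma$ with $|\Psi(g_{\gamma|n}(0))|\leq(2s)^n$, so that $\Psi(\gamma(f))=0$. For a general $\Psi\in\mathcal P$ and $|t-\Psi(0)|\leq|a|/4$, apply this to $(\Psi-t)/a\in\mathcal S$.
\end{proof}

\begin{Lem}\label{unique}
A holomorphic function on $\frac34B$ which vanishes on $X_f$ is zero.
\end{Lem}

\begin{proof}
Let $\phi\not\equiv0$ be such a function. After replacing it by one of its derivatives, we can assume that $\phi=0$ on $X_f$ and that $D\phi\neq0$ at some point $\gamma(f)$. For $n\geq1$, put $\phi_n=\phi\circ g_{\gamma|n}$, and let $p_n\in X_f$ be the point whose itinerary is $\gamma$ with the first $n$ letters removed. Define
$$\ell_n=D\phi_n(p_n)\neq0,\qquad \epsilon_n=\sup_B\|D\phi_n-\ell_n\|/\|\ell_n\|.$$
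Let $g$ be the branch given by the $(n+1)$-st letter of $\gamma$. On $g(B)$, which contains $p_n$, the Schwarz lemma gives $\|D\phi_n-\ell_n\|=O(s)\epsilon_n\|\ell_n\|$. As $Dg=s(M+O(\eta))$, it follows that $\epsilon_{n+1}\leq O(s)\epsilon_n+O(\eta)$. So $\epsilon_n=O(\eta)$ for large $n$.

Since $\phi_n$ vanishes on $X_f$, this set lies within $O(\eta)$ of an affine hyperplane. But every point of $\frac12B$ is within $\eta+2s$ of $X_f$, by the second condition of Definition \ref{rich}. This is a contradiction.
\end{proof}

We will use $k$ linearizing coordinates. For $1\leq l\leq k$, choose a branch $g$ associated with the linear map $A_l$, and let $r$ be its fixed point. The dominant eigenvalue of $MA_l$ is $\ii$, with eigenvector $(1,0)$, and the other eigenvalues are $1/2$. The corresponding eigenform is
$$\xi_1=x,\qquad\xi_l=x+\frac{\ii\eta}{\ii-1/2}\,y_{l-1}\quad(l\geq2).$$
By (\ref{eqbranch}), $Dg(r)$ has a simple dominant eigenvalue $\alpha=s(\ii+O(\eta^2))$, an eigenvector $e=(1,O(\eta^2))$, and an eigenform $\xi=\xi_l+O(\eta^2)$ with $\xi(e)=1$. All these depend holomorphically on $f$. Note that $\alpha$ is not real.

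The remainder $E(z)=g(z)-r-Dg(r)(z-r)$ is $O(\eta^2s\|z-r\|^2)$, and $g^n(z)-r=O((2s)^n)$ on $2B$. From the identity
$$g^m(z)-r=Dg(r)^m(z-r)+\sum_{n<m}Dg(r)^{m-1-n}E(g^n(z)),$$
we deduce that $\alpha^{-m}(g^m(z)-r)$ converges uniformly on $U\times2B$ to $\Pi(z)e$, where
$$\Pi(z)=\xi(z-r)+\sum_{n\geq0}\alpha^{-n-1}\xi\big(E(g^n(z))\big)=\xi_l(z-r)+O(\eta^2).$$
In particular, $\Pi\in\mathcal P$, $\Pi(r)=0$ and $\Pi\circ g=\alpha\Pi$.

For $\Psi\in\mathcal P$, the number $|D\Psi(r)e|$ is between $[\Psi]/2$ and $2[\Psi]$, and the second derivatives of $\Psi$ near $r$ are $O([\Psi])$. Taylor's formula therefore gives
\begin{equation}\label{eqlin}
\frac{\Psi(g^m(z))-\Psi(r)}{\alpha^m\,D\Psi(r)e}\ \longrightarrow\ \Pi(z)\qquad\mbox{as }m\to\infty,
\end{equation}
uniformly in $f\in U$, $z\in B$ and $\Psi\in\mathcal P$.

Write $\Pi^l$ for the function obtained from $A_l$. The linear map $(\xi_1,\dots,\xi_k)$ has an inverse of norm $O(1/\eta)$, while the errors are $O(\eta^2)$ in $C^1(B)$. Hence ${\bf\Pi}=(\Pi^1,\dots,\Pi^k)$ is injective on $B$.

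\subsection{\bf Critical relations}

For an itinerary $\gamma$, consider the holomorphic function on $U$
$$\theta_\gamma(f)=\Phi_f(\gamma(f)).$$
It is the uniform limit of the functions $\Theta_n(f,z)=\Phi_f(g_{\gamma|n,f}(z))$ on $U\times B$, whose zeros lie in $\widehat f^{n+1}(\Crit)$. So Lemma \ref{slice} applies to $\theta_\gamma$, with $W=B$, in any family of maps of $U$.

We say that $f\in U$ is {\it spreading} if, for every word $u$, there is an itinerary $\gamma$ which contains $u$ as a block and satisfies $\theta_\gamma(f)=0$.

\begin{Lem}\label{spread}
\begin{enumerate}
\item In every non-empty open subset of $U$, there is a function $\theta_\gamma\not\equiv0$ which has zeros, and all its zeros are spreading.
\item Almost every $f\in U$ is spreading.
\end{enumerate}
\end{Lem}

\begin{proof}
Fix $f\in U$ and put $f_t=\tau_t\circ f$, where $\tau_t(x,y)=(x+t,y)$ and $t$ is small. Then $\Phi_t=\Phi-t$ and $g_{j,t}=g_j\circ\tau_{-t}$. For every word $w$, we get $\|\partial_tg_{w,t}(0)\|\leq\sum_{n\geq1}(2s)^n\leq3s$. Hence the function $h_w(t)=\Phi_t(g_{w,t}(0))$ satisfies
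\begin{equation}\label{eqtrans}
|h_w'+1|\leq1/2
\end{equation}
on a disc which does not depend on $w$. The same holds for $t\mapsto\theta_\gamma(f_t)$. In particular no $\theta_\gamma$ is identically zero.

By Lemma \ref{blender}, there is $\gamma$ with $\theta_\gamma(f)=0$. Let $\gamma^*$ consist of a long prefix of $\gamma$ followed by the concatenation of all words. Then $\theta_{\gamma^*}(f)$ is as small as we wish, so $\theta_{\gamma^*}(f_t)=0$ for some small $t$ by (\ref{eqtrans}). Every zero of $\theta_{\gamma^*}$ is spreading, which proves the first point.

For the second, fix a word $u$. Let $N_u$ be the Borel set of maps at which no $\theta_{wu\gamma'}$ vanishes. By Fubini's theorem and the Lebesgue density theorem, it suffices to show that, for every $f\in U$, the origin is not a density point of $\{t:f_t\in N_u\}$.

Take $\gamma$ as above, $w=\gamma|n$ and $\varrho=[\Phi\circ g_w]$. By Lemma \ref{blender}, $\varrho$ is exponentially small in $n$, and the harmonic function $t\mapsto\log[\Phi_t\circ g_{w,t}]$ is bounded by a constant times $n$ on a fixed disc. So is its gradient near $0$. Thus, for large $n$,
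$$[\Phi_t\circ g_{wu,t}]\geq(s/2)^{|u|}\varrho/2\qquad\mbox{for }|t|\leq9\varrho,$$
where $|u|$ is the length of $u$.

The function $\Phi\circ g_w$ has a zero in $B$, so $|h_{wu}(0)|\leq4\varrho$. By (\ref{eqtrans}), $h_{wu}$ has a zero $t_1$ with $|t_1|\leq8\varrho$. If $|t-t_1|\leq(s/2)^{|u|}\varrho/20$, then $|h_{wu}(t)|\leq[\Phi_t\circ g_{wu,t}]/5$. By Lemma \ref{blender}, $\Phi_t\circ g_{wu,t}$ then vanishes at a point of $X_{f_t}$, that is, $f_t\notin N_u$. These values of $t$ fill a fixed proportion of the disc of radius $9\varrho$. Letting $n\to\infty$ concludes the proof.
\end{proof}

\subsection{\bf Construction of a conjugacy}

\begin{Lem}\label{rigid}
Let $(f_\lambda)_{\lambda\in Y}$ be a holomorphic family of maps of $U$, where $Y$ is a ball centered at $0$. Assume that $f_0$ is spreading, and that each function $\theta_\gamma$ is either identically zero or nowhere zero on $Y$. Then $f_\lambda$ is conjugate to $f_0$ in ${\rm PGL}_{k+1}$ for $\lambda$ close to $0$.
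\end{Lem}

\begin{proof}
We write $\gamma(\lambda)$ and $X_\lambda$ for $\gamma(f_\lambda)$ and $X_{f_\lambda}$. In the first two steps, we fix $l$ and use the associated objects $g,r,\alpha,e,\Pi$. Let $j$ be the letter of $g$.

\medskip
{\it Step 1: the set $\Pi_\lambda(X_\lambda)$ moves holomorphically.} Let $\gamma,\gamma'$ be two itineraries. Since $f_0$ is spreading, for each $m$ there are a word $w_m$ and an itinerary $\gamma_m$ with $\gamma_m|m=\gamma|m$ such that $\theta_{w_mj^m\gamma_m}$ vanishes at $0$. It then vanishes on $Y$.

Put $\Psi_{m,\lambda}=\Phi_\lambda\circ g_{w_m,\lambda}\in\mathcal P$. By (\ref{eqlin}),
$$\frac{\theta_{w_mj^m\gamma'}(\lambda)}{\alpha_\lambda^m\,D\Psi_{m,\lambda}(r_\lambda)e_\lambda}
=\frac{\Psi_{m,\lambda}(g_\lambda^m(\gamma'(\lambda)))-\Psi_{m,\lambda}(g_\lambda^m(\gamma_m(\lambda)))}{\alpha_\lambda^m\,D\Psi_{m,\lambda}(r_\lambda)e_\lambda}$$
converges uniformly on $Y$ to $\Pi_\lambda(\gamma'(\lambda))-\Pi_\lambda(\gamma(\lambda))$. By Hurwitz's theorem, this limit is identically zero or nowhere zero. Hence
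$$H_\lambda\big(\Pi_0(\gamma(0))\big)=\Pi_\lambda(\gamma(\lambda))$$
defines a holomorphic motion of $\Pi_0(X_0)$. It satisfies $H_\lambda(0)=0$ and $H_\lambda(\alpha_0t)=\alpha_\lambda H_\lambda(t)$.

\medskip
{\it Step 2: $H_\lambda$ is $\Cc$-linear.} Fix $\lambda$. By Lemma \ref{blender}, $\Pi_0(X_0)$ contains an open disc. On this disc, $H_\lambda$ is an orientation preserving quasiconformal map, by the $\lambda$-lemma (\cite{MSS}). So it is differentiable with positive Jacobian almost everywhere (\cite{Ah}). Choose such a point $t_0=\Pi_0(\gamma(0))$, and let $\mathcal L$ be the differential at $t_0$.

Put $\widetilde\Psi_{n,\lambda}=\Pi_\lambda\circ g_{\gamma|n,\lambda}\in\mathcal P$ and $b_n(\lambda)=D\widetilde\Psi_{n,\lambda}(r_\lambda)e_\lambda$. The set $\widetilde\Psi_{n,0}(X_0)$ contains $t_0$ and has diameter $O(|b_n(0)|)$, which tends to $0$. Also, $H_\lambda$ sends $\widetilde\Psi_{n,0}(\gamma'(0))$ to $\widetilde\Psi_{n,\lambda}(\gamma'(\lambda))$ for every itinerary $\gamma'$. So, as $n\to\infty$,
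$$\widetilde\Psi_{n,\lambda}(g^m_\lambda(\gamma'(\lambda)))-\widetilde\Psi_{n,\lambda}(r_\lambda)
=\mathcal L\Big(\widetilde\Psi_{n,0}(g^m_0(\gamma'(0)))-\widetilde\Psi_{n,0}(r_0)\Big)+o(|b_n(0)|),$$
uniformly in $m$ and $\gamma'$. For each $m$, choose $n$ so large that the error is at most $|b_n(0)\alpha_0^m|/m$. Put $\beta_m=b_n(0)\alpha_0^m$ and $\beta_m'=b_n(\lambda)\alpha_\lambda^m$. Using (\ref{eqlin}) on both sides, we find, for every $t\in\Pi_0(X_0)$,
$$\frac{\beta_m'}{|\beta_m|}\big(H_\lambda(t)+o(1)\big)=\mathcal L\Big(\frac{\beta_m}{|\beta_m|}\,t\Big)+o(1)\qquad\mbox{as }m\to\infty.$$
Pass to a subsequence along which $\beta_m/|\beta_m|$ converges. Taking one value $t\neq0$, for which $H_\lambda(t)\neq0$, we see that $\beta'_m/|\beta_m|$ has a finite non-zero limit. Therefore $H_\lambda(t)=at+a'\overline t$ on all of $\Pi_0(X_0)$, with $|a|>|a'|$.

The relation $H_\lambda(\alpha_0t)=\alpha_\lambda H_\lambda(t)$, which holds on a disc, gives $\alpha_\lambda=\alpha_0$ and $a'\overline{\alpha_0}=a'\alpha_0$. Since $\alpha_0$ is not real, $a'=0$. We have shown that
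$$\Pi^l_\lambda(\gamma(\lambda))=a_l(\lambda)\,\Pi^l_0(\gamma(0))\qquad\mbox{for all }\gamma,$$
and this formula shows that $a_l$ is holomorphic with $a_l(0)=1$.

\medskip
{\it Step 3: the conjugacy.} For $\lambda$ close to $0$, the holomorphic map
$$h_\lambda={\bf\Pi}_\lambda^{-1}\circ{\rm diag}(a_1(\lambda),\dots,a_k(\lambda))\circ{\bf\Pi}_0:\tfrac34B\longrightarrow B$$
is well defined, and $h_0={\rm id}$. It sends $\gamma(0)$ to $\gamma(\lambda)$ for every $\gamma$. So, for each branch $g_j$, we have $h_\lambda\circ g_{j,0}=g_{j,\lambda}\circ h_\lambda$ on $X_0$, and then on $\frac34B$ by Lemma \ref{unique}. It follows that
\begin{equation}\label{eqconj}
h_\lambda=f_\lambda\circ h_\lambda\circ g_{j,0}\qquad\mbox{on }\tfrac34B.
\end{equation}
If $g_j$ is associated with $A\in\mathcal A$, then $g_{j,0}(U_A)\subset\frac34B$, so the right-hand side is holomorphic on $U_A$. By (\ref{eqcover}), these extensions agree on the sets $V_A\cap V_{A'}$. They define a holomorphic map $h_\lambda:\Pp^k\to\Pp^k$, which depends continuously on $\lambda$. As $h_0={\rm id}$, it has degree one and is an automorphism. Finally (\ref{eqconj}) gives $h_\lambda\circ f_0=f_\lambda\circ h_\lambda$ on an open set, hence everywhere.
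\end{proof}

\subsection{\bf Proof of Theorem \ref{Th2}}

In a stable family parametrized by a ball, each $\theta_\gamma$ is identically zero or nowhere zero, by Lemma \ref{slice} with $m=0$. So spreading maps are rigid by Lemma \ref{rigid}. By Lemma \ref{spread}, almost every map in $U$ is rigid.

Now let $Y_0\subset U$ be a non-empty connected open set. We construct connected submanifolds $Y_0\supset Y_1\supset\dots\supset Y_{D_d}$, where $Y_{i+1}$ is a non-empty open subset of the regular part of $\{\theta_\gamma=0\}\cap Y_i$ for some $\theta_\gamma$ which is not identically zero on $Y_i$.

The first point of Lemma \ref{spread} provides $Y_1$, and all its elements are spreading. Suppose that $Y_i$ is constructed, with $1\leq i<D_d$. Then $\dim Y_i>\dim{\rm PGL}_{k+1}$, so no open subset of $Y_i$ is contained in a conjugacy class. By Lemma \ref{rigid}, some $\theta_\gamma$ has a zero on $Y_i$ without vanishing identically. This gives $Y_{i+1}$.

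By Lemma \ref{slice} and descending induction, $T_{Y_i}^{D_d-i}\neq0$ for every $i$. For $i=0$, this says that $\mb\neq0$ on $Y_0$. As $Y_0$ is arbitrary, $U$ is contained in the support of $\mb$. \qed

\section{\bf Proof of Theorem \ref{Th1}}

In this section, the constants $c,C,C_1,\dots$ may depend on $k$, $\eta$, $\rho$ and $\delta$, but not on $d$. The probabilistic input is the following lemma, whose proof is postponed to paragraph \ref{barrier}.

\begin{Lem}\label{proba}
There exist $R,c>0$ such that the following holds for large $d$. Let $P$ be one of the models, and let $o_1,\dots,o_N\in\frac12\overline B$ be points at mutual distances at least $Rs$. Then the set of maps which display $P$ at none of these points has volume at most $3e^{-cN}$.
\end{Lem}

\subsection{\bf A random map is rich}

By Theorem \ref{Th2}, we only have to bound the volume of $\Hd\setminus\mathcal R_d$.

Fix finitely many balls in $\frac12B$ such that every point of $\frac12B$ is at distance at most $\eta$ from all the points of one of them. Each ball contains at least $cd^k$ points which are $Rs$-separated. By Lemma \ref{proba}, outside a set of volume $Ce^{-cd^k}$, each model is displayed in each of these balls. This gives the fold and the first two conditions of Definition \ref{rich}.

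For the third, note that the functions of $\mathcal S$ are bounded by $2$ on $B$. On $\frac12\overline B$, they are within $s/100$ of their Taylor polynomials of degree $C\log d$. These polynomials lie in a bounded subset of a space of dimension at most $C(\log d)^k$. So there is a set $\mathcal S'\subset\mathcal S$ of cardinality at most $\exp(C(\log d)^{k+1})$ such that every function in $\mathcal S$ is within $s/10$, on $\frac12\overline B$, of a function in $\mathcal S'$.

Let $\Psi=x+\psi\in\mathcal S'$. For $\|y\|\leq1/8$, the map $x\mapsto-\psi(x,y)$ is a contraction of the disc $\{|x|\leq1/3\}$. Its fixed point gives a zero of $\Psi$ in $\frac12B$. Letting $y$ run over a lattice of mesh $Rs$, we obtain at least $cd^{k-1}$ zeros which are $Rs$-separated. By Lemma \ref{proba}, outside a set of volume $3e^{-cd^{k-1}}$, the model $P_{A_1}$ is displayed at one of them. If this happens for every $\Psi\in\mathcal S'$, the third condition holds. Therefore
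$${\rm vol}(\Hd\setminus\mathcal R_d)\leq Ce^{-cd^k}+3\exp\big(C(\log d)^{k+1}-cd^{k-1}\big).$$
Since $k\geq2$, this is at most $e^{-cd^{k-1}/2}$ for large $d$, and Theorem \ref{Th1} follows. \qed

\subsection{\bf Proof of Lemma \ref{proba}}\label{barrier}

Let $\mathcal E$ be the space of $(k+1)$-tuples $F$ of polynomials of degree at most $d$ on $\Cc^k$. Put
$$|F|(z)=\frac{\|F(z)\|}{(1+\|z\|^2)^{d/2}},\qquad\|F\|_{\mathcal E}^2=\binom{d+k}k\int|F|^2\,\omega^k.$$
If $F$ is a standard complex Gaussian vector in $\mathcal E$, then the map $f=[F]$ has law ${\rm vol}$. By unitary invariance, $\mathbb E|F|^2(z)=k+1$ at every point.

For $o\in\frac12\overline B$, put $K_o(z)=(1+\langle z,o\rangle)/\sqrt{1+\|o\|^2}$. We normalize the distance so that $|K_o(z)|(1+\|z\|^2)^{-1/2}=\cos\dist(z,o)$. Let $B_j=B(o_j,2\rho s)$ and $B_j^+=B(o_j,3\rho s)$. On $B_j^+$, the function $\cos^d\dist(z,o_j)$ is bounded below. The mean value inequality for $F/K_{o_j}^d$ then gives
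\begin{equation}\label{eqmean}
\sup_{B_j}|F|^2\leq Cd^k\int_{B_j^+}|F|^2\,\omega^k.
\end{equation}
We will take $R>6\rho$, so that the balls $B_j^+$ are disjoint. The constants below do not depend on $R$.

\medskip
{\it The barriers.} Write $P=[Q]$, where $Q:\Cc^k\to\Cc^{k+1}\setminus\{0\}$ is polynomial of degree at most $2$. Define
$$\sigma_j(z)=K_{o_j}(z)^{d-2}\,Q\Big(\frac{z-o_j}s\Big)\in\mathcal E,$$
so that $[\sigma_j](o_j+s\zeta)=P(\zeta)$. With $t=\dist(z,o_j)$, we have $\|z-o_j\|^2/(1+\|z\|^2)\leq Ct^2$ and $\cos t\leq e^{-t^2/2}$. Hence
$$|\sigma_j|(z)\leq C(1+dt^2)e^{-(d-2)t^2/2}\leq Ce^{-dt^2/4},\qquad |\sigma_j|\geq c_1>0\ \mbox{ on }B_j.$$
Since the points $o_j$ are $Rs$-separated, it follows that
$$\sum_j|\sigma_j|\leq C,\qquad d^k\int|\sigma_j|\,\omega^k\leq C,\qquad\sum_{j\neq i}\sup_{B_j}|\sigma_i|\leq\varepsilon(R)\quad\mbox{for each }i,$$
where $\varepsilon(R)$ does not depend on $d$ and tends to $0$ as $R\to\infty$.

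By the Cauchy--Schwarz inequality, $|\sum t_j\sigma_j|^2\leq C\sum|t_j|^2|\sigma_j|$. So there is a constant $\epsilon\in\,]0,1]$ such that the operator $\Sigma:(t_j)\mapsto\epsilon\sum t_j\sigma_j$ from $\Cc^N$ to $\mathcal E$ has norm at most $1$. We can therefore realize the Gaussian vector $F$ as
$$F=F'+\epsilon\sum_j\chi_j\sigma_j,\qquad F'=({\rm id}-\Sigma\Sigma^*)^{1/2}G,$$
where $G$ is a standard Gaussian vector in $\mathcal E$, the $\chi_j$ are standard complex Gaussian variables, and all are independent.

\medskip
{\it The background term.} The quantity $\mathcal N=\big(d^k\sum_j\int_{B_j^+}|F'|^2\omega^k\big)^{1/2}$ is a $C$-Lipschitz function of $G$. The covariance of $F'$ is at most the identity, so $\mathbb E\,\mathcal N^2\leq CN$. By Gaussian concentration (\cite{Le}), we have $\mathcal N\leq C\sqrt N$ outside an event of probability $e^{-N}$. By (\ref{eqmean}), there is then a set $I$ of at least $N/2$ indices, determined by $F'$, such that
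$$\sup_{B_j}|F'|\leq C_1\qquad\mbox{for }j\in I.$$

\medskip
{\it Conclusion.} Choose $C_2$ with $\arcsin\frac{C_1+1}{\epsilon c_1C_2}<\delta$, and let $q=e^{-C_2^2}$ be the probability that $|\chi_j|>C_2$. The $\chi_j$ are independent of $I$. By Chernoff's bound, outside two events of probability at most $e^{-cN}$ each, at least $qN/4$ indices $j\in I$ satisfy $|\chi_j|>C_2$, and $\sum_j|\chi_j|\leq2N$.

The last inequality implies that $\sum_j\sup_{B_j}\sum_{i\neq j}|\chi_i||\sigma_i|\leq2\varepsilon(R)N$. We now fix $R$ with $2\varepsilon(R)<q/4$. Then there is an index $j\in I$ such that $|\chi_j|>C_2$ and $\sum_{i\neq j}|\chi_i||\sigma_i|\leq1$ on $B_j$. On this ball,
$$|F-\epsilon\chi_j\sigma_j|\leq C_1+1\qquad\mbox{and}\qquad|\epsilon\chi_j\sigma_j|\geq\epsilon c_1C_2.$$
Hence $\dist([F],[\sigma_j])<\delta$ on $B_j$, and $f$ displays $P$ at $o_j$. \qed

\section{\bf Proof of Theorem \ref{Th3}}

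Here $k\geq2$, $d\geq2$ and $1\leq p\leq d/2$ are fixed. We keep the coordinates $z=(x,y)$ and the notation of paragraph \ref{background}, and discard the rest. The idea is to place the pieces of the Julia set so that a postcritical hypersurface can meet only one of them at a time.

\subsection{\bf The open set}

Put $G(y)=(y_1^d-1,\dots,y_{k-1}^d-1)$, and fix a zero $\zeta_0$ of $G$. Choose affine functions $\ell_1,\dots,\ell_d$ of $y$ such that the $d^k$ numbers $\ell_i(\zeta)$, where $G(\zeta)=0$, lie in the unit disc and are pairwise distinct, except that
$$\ell_{2i-1}(\zeta_0)=\ell_{2i}(\zeta_0)=:x_i\qquad(1\leq i\leq p).$$
To do so, prescribe the values at $\zeta_0$, take generic linear parts, and rescale.

Let $Q(x,y)=\prod_i(x-\ell_i(y))$, and let $\mathcal Z$ be the finite set $\{Q=0,\ G=0\}$. Distinct points of $\mathcal Z$ have distinct $x$-coordinates. At the points $a_i=(x_i,\zeta_0)$, we have $\partial_xQ=0$ and $\partial_x^2Q\neq0$. At the other points of $\mathcal Z$, which we call simple, $\partial_xQ\neq0$.

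Let $e_1,\dots,e_p$ be the polynomials of degree $p-1$ with $e_i(x_j)=\delta_{ij}$. For $K$ large and $c\in\Cc^p$ with all $|c_i|\leq2$, define
$$f_c(x,y)=\Big(KQ(x,y)+\sum_ic_ie_i(x),\ K^2G(y)\Big).$$
The homogeneous parts of degree $d$ have no common zero other than the origin, so $f_c\in\Hd$.

Put $W=\{|x|<4,\ \|y\|<k\}$, and let $B_a$ be the closed ball of radius $\epsilon$ centered at $a\in\mathcal Z$. We take $\epsilon<1/4$ so small that:
\begin{itemize}
\item the balls $B_a$ lie in $W$, and the $x$-coordinates of their centers are more than $4\epsilon$ apart,
\item $\|G(y)-G(y')\|\geq\|y-y'\|$ for $(x,y)$ and $(x',y')$ in the same ball,
\item $\partial_xQ\neq0$ on $B_a$ if $a$ is simple,
\item $\|D\partial_xQ-D\partial_xQ(a_i)\|<\frac12|\partial_x^2Q(a_i)|$ on $B_{a_i}$.
\end{itemize}
Say that two points are {\it $t$-aligned} if $|x-x'|\leq t\|y-y'\|$. Let $t_0\geq1$ be the maximum over $i$ of $1+2\|\partial_y\partial_xQ(a_i)\|/|\partial_x^2Q(a_i)|$. For $K$ large, every $f=f_c$ has the following properties.
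\begin{enumerate}
\item[(a)] The set $f^{-1}(\overline W)$ is contained in the interior of $\bigcup_aB_a$.
\item[(b)] There is no critical point in $B_a$ if $a$ is simple. Any two points of $C^i_f:=\Crit(f)\cap B_{a_i}$ are $t_0$-aligned.
\item[(c)] Two $t_0$-aligned points of the same ball $B_a$ have $(\epsilon/k)$-aligned images.
\end{enumerate}

Indeed, $f_c^{-1}(\overline W)$ shrinks to $\mathcal Z$ as $K\to\infty$, which gives (a). Up to a non-vanishing factor, the Jacobian of $f_c$ on the balls is $\partial_xQ+K^{-1}\sum c_ie_i'$, which is $C^1$-close to $\partial_xQ$. Integrating its differential along the segment between two of its zeros gives (b). In (c), the $x$-coordinates of the images differ by at most a constant times $K\|y-y'\|$, and their $y$-coordinates by at least $K^2\|y-y'\|$.

Once $K$ is fixed, these arguments persist under small perturbations of the map. We let $\Omega$ be a neighborhood in $\Hd$ of the compact family $(f_c)$ on which (a), (b) and (c) hold.

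Let $B'\subset W$ be the closed ball with center $(3,0)$ and radius $1/2$. For $n\geq1$, define
$$E_n^i=\{f\in\Omega:\ f^n(C_f^i)\cap B'\neq\emptyset\},\qquad O_n^i=\{f\in\Omega:\ f^n(C_f^i)\cap\overline W=\emptyset\}.$$
The set $E_n^i$ is closed in $\Omega$ and the set $O_n^i$ is open. By (a), we have $O_n^i\subset O_{n+1}^i$. Clearly $E_n^i\cap O_n^i=\emptyset$.

\begin{Lem}\label{escape}
We have $E_n^i\subset O_{n+1}^i$. In particular, for fixed $i$, the sets $E_n^i$ are pairwise disjoint.
\end{Lem}

\begin{proof}
Let $z,z'\in C_f^i$ be such that $f^n(z),f^n(z')\in\overline W$. By (a), all their earlier iterates lie in $\bigcup B_a$. Two $(\epsilon/k)$-aligned points of $\overline W$ have $x$-coordinates which differ by at most $2\epsilon$. So, if both are in $\bigcup B_a$, they are in the same ball. By (b), (c) and induction, $f^m(z)$ and $f^m(z')$ are $(\epsilon/k)$-aligned for $1\leq m\leq n$.

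Thus the $x$-coordinates of any two points of $f^n(C_f^i)\cap\overline W$ differ by at most $2\epsilon$. We have $|x|\geq5/2$ on $B'$ and $|x|<5/4$ on $\bigcup B_a$. If $f^n(C_f^i)$ meets $B'$, it therefore avoids $\bigcup B_a$, and $f\in O^i_{n+1}$ by (a).
\end{proof}

\subsection{\bf Vanishing of $\Tb^{p+1}$ and density of stability}

Let $\nu$ be a smooth probability form of top degree on $\Pp^k$, supported in $B'$. Consider the positive closed currents on $\Omega$
$$T_n=d^{-kn}\,\pi_*\big((\widehat f^n)^*\widehat\nu\wedge[\Crit]\big).$$
By (a) and (b), the support of $T_n$ is contained in $\bigcup_iE_n^i$. The next estimate plays the role, for the critical hypersurface, of the estimates for marked points in \cite{DeT}.

\begin{Lem}\label{conv}
We have $T_n=dd^cL_n$, where the $L_n$ are psh and converge locally uniformly to $L$.
\end{Lem}

\begin{proof}
Write $\nu=\omega^k+dd^c\Xi$, where $\Xi$ is a smooth real form with $-C\omega^{k-1}\leq\Xi\leq C\omega^{k-1}$. By (\ref{eqBB}), $T_n-\Tb=dd^cu_n$, where
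$$u_n=\pi_*\Big(\Big(v_n\sum_{j=0}^{k-1}\widehat\omega_n^j\wedge\widehat T^{k-1-j}+d^{-kn}(\widehat f^n)^*\widehat\Xi\Big)\wedge[\Crit]\Big).$$
For each $j$, the distribution $\pi_*(\widehat\omega_n^j\wedge\widehat T^{k-1-j}\wedge[\Crit])$ is constant, equal to the degree $(k+1)(d-1)$ of the critical divisor. Moreover, $d^{-kn}(\widehat f^n)^*\widehat\Xi$ lies between $\pm Cd^{-n}\widehat\omega_n^{k-1}$. So $u_n$ is given by a function which is locally $O(d^{-n})$ almost everywhere. As $L$ is continuous, the psh representative $L_n$ of $L+u_n$ satisfies $L_n-L=O(d^{-n})$ everywhere.
\end{proof}

By Lemma \ref{escape}, a point of $\Omega$ belongs to the supports of at most $p$ of the currents $T_n$. Hence
$$T_n\wedge T_{n+1}\wedge\dots\wedge T_{n+p}=0.$$
Letting $n\to\infty$ and using Lemma \ref{conv}, we obtain $\Tb^{p+1}=0$ on $\Omega$.

Now let $U\subset\Omega$ be a non-empty open set. For $i=1,\dots,p$ in turn, proceed as follows. If $U$ meets some $O^i_n$, replace it by $U\cap O_n^i$, which avoids $E_m^i$ for all $m\geq n$. If it meets none, it avoids all the $E_m^i$, by Lemma \ref{escape}. We end with a non-empty open set on which $T_m=0$ for all large $m$. On this set $\Tb=0$, so the stable maps are dense in $\Omega$.

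\subsection{\bf Non-vanishing of $\Tb^p$}

We work in the family $(f_c)$, with $|c_i|<2$. By (a), the measures $d^{-kn}(f_c^n)^*\nu$, which converge to $\mu_{f_c}$, are supported in $\bigcup B_a$. So $\mu_{f_c}(W)=1$.

Choose a simple point $a\in\mathcal Z$, for instance one with $y\neq\zeta_0$. For $K$ large, $f_c$ has a contracting inverse branch $g_c:W\to B_a$, holomorphic in $c$. Its fixed point $r_c$ tends to $a$ as $K\to\infty$, uniformly in $c$.

Near $a_i$, the critical points of $f_c$ whose images satisfy $\|y\|<k$ are of the form $(x_i+O(1/K),\zeta_0+O(1/K^2))$. At such a point, two factors of $Q$ are $O(1/K)$, so that $KQ=O(1/K)$. The images of these points therefore form a graph $x=\varphi_{i,c}(y)$ over $\{\|y\|<k\}$, holomorphic in $c$, with $\varphi_{i,c}=c_i+O(1/K)$.

Put $\Phi_{i,c}=x-\varphi_{i,c}(y)$ and $\theta_i(c)=\Phi_{i,c}(r_c)$. This function is the limit of the $\Phi_{i,c}\circ g_c^n$, so Lemma \ref{slice} applies to it. As $K\to\infty$, $\theta_i(c)$ converges uniformly to $x(a)-c_i$, and $|x(a)|<1$. So, if $K$ was chosen large enough, $(\theta_1,\dots,\theta_p)$ is a system of local coordinates centered at some parameter. Applying Lemma \ref{slice} to the submanifolds $\{\theta_1=\dots=\theta_i=0\}$, for $i=p-1,\dots,0$, we get $(dd^cL)^p\neq0$ in the family $(f_c)$.

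If $\Tb^p$ were zero on $\Omega$, then $(dd^cL)^p$ would vanish on almost every small translate of this family in the space of coefficients. By continuity of $L$, it would vanish on the family itself. Hence $\Tb^p\neq0$ on $\Omega$.

Thus $\Omega$ meets ${\rm Bif}$ but does not meet its interior. Since $p+1\leq D_d$, it does not meet the support of $\mb$ either. This proves Theorem \ref{Th3}. \qed

\end{document}
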